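# Intrinsic ultracontractivity of planar domains: a necessary and sufficient condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which planar domains of finite area have an intrinsically ultracontractive Dirichlet heat semigroup. The criterion is geometric, and nothing is assumed about the boundary or the connectivity. We also compute exactly the time at which intrinsic ultracontractivity sets in, and we characterize the property for all simply connected planar domains, of any area. For planar domains of finite area the property is bi-Lipschitz invariant. In every higher dimension, a linear map arbitrarily close to the identity can destroy it, even for a bounded domain.

## 1. Introduction

For an open set $U$, let $\lambda(U)$ be the bottom of the spectrum of the Dirichlet Laplacian, with $\lambda(\emptyset)=\infty$. Let $D$ be a domain with $\lambda(D)>0$, heat kernel $p_D$, Green function $G$ and base point $o$. Let $T(D)\in[0,\infty]$ be the infimum of those $t>0$ for which $D$ has a positive ground state $\varphi\in L^2$ and
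$$p_D(t,x,y)\le C_t\,\varphi(x)\varphi(y)\qquad(x,y\in D).\tag{1.1}$$
The domain is *intrinsically ultracontractive* (IU) if $T(D)=0$. The matching lower bounds then follow [DS].

### Previous results

Davies and Simon [DS] introduced this notion in 1984. They showed that bounded Lipschitz domains are IU and that some bounded planar domains are not. The basic problem since then has been to decide from the geometry which domains are IU.

Write $\delta(x)=\operatorname{dist}(x,\partial D)$, and let $q(x)=\inf_\gamma\int_\gamma ds/\delta$ be the quasihyperbolic distance from $o$. Bañuelos [Ba] proved IU under a capacity density condition when $q\le C\delta^{-\beta}$ with $\beta<2$. Other sufficient conditions are due to Davis [Da], Bass and Burdzy [BB], and Cipriani [Ci].

The best general sufficient condition known to me is that of Aikawa [Ai], extended to manifolds by Aikawa, van den Berg and Masamune [ABM]. A domain with discrete spectrum is IU if
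$$\int_0^{\varepsilon_0} w\big(\{G(\cdot,o)<\varepsilon\}\big)^2\,\frac{d\varepsilon}{\varepsilon}<\infty\quad\text{for some }\varepsilon_0>0.\tag{1.2}$$
Here $w$ is the capacitary width. It satisfies $w(U)^2\asymp1/\lambda(U)$ in $\mathbb R^n$, and also on manifolds when $w(U)$ is small.

Necessary and sufficient geometric conditions were found by Bañuelos and Davis [BD] for planar domains bounded by graphs, and were extended by Méndez-Hernández [MH]. To my knowledge, no characterization was known even for bounded simply connected domains.

### New results

Put
$$\Theta(D)=\limsup_{\varepsilon\to0}\frac{\log(1/\varepsilon)}{\lambda(\{x\in D:G(x,o)<\varepsilon\})}.$$

In the plane we also use a purely geometric quantity. Let $\operatorname{cap}$ denote logarithmic capacity, and fix $0<\eta\le\eta_0$, where $\eta_0$ is a small absolute constant. Call an open disc $B$ of radius $r(B)$ *free* if $\operatorname{cap}(\overline B\setminus D)<\eta\, r(B)$. For $x\in D$ define
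$$\rho(x)=\inf\{r>0:B(x,r)\text{ is not free}\},\qquad k(x)=\inf_\gamma\int_\gamma\frac{ds}{\rho},$$
where $\gamma$ runs over rectifiable curves in $D$ from $o$ to $x$. Let $k(B)=\inf_{B\cap D}k$ and
$$\Gamma(D)=\lim_{s\to\infty}\ \sup\{r(B)^2k(B):B\text{ free},\ k(B)\ge s\},\qquad \sup\emptyset=0.$$

**Theorem 1.** *For every domain $D\subset\mathbb R^2$ of finite area,*
$$T(D)=2\,\Theta(D)\qquad\text{and}\qquad c_\eta\Gamma(D)\le T(D)\le C_\eta\Gamma(D).$$
*In particular, the following are equivalent:*

1. *$D$ is IU.*
2. *$w(\{G(\cdot,o)<\varepsilon\})^2\log(1/\varepsilon)\to0$ as $\varepsilon\to0$.*
3. *$r(B)^2k(B)\to0$ as $k(B)\to\infty$ through free discs.*

**Corollary 2.** *Let $D\subset\mathbb R^2$ be a domain of finite area.*

*(a) Suppose that for some $\kappa>0$ we have $\operatorname{cap}(\overline B(\xi,r)\setminus D)\ge\kappa r$ for all $\xi\in\partial D$ and $r>0$. This holds whenever $D$ is simply connected. Then*
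$$D\text{ is IU}\iff\delta(x)^2q(x)\to0\ \text{ as }q(x)\to\infty .$$

*(b) If $F:D\to D'$ is a locally $L$-bi-Lipschitz homeomorphism, then $T(D')\le C_LT(D)$. In particular, $D$ is IU if and only if $D'$ is.*

For example, attach disjoint square rooms of side $2^{-i}$ to a square, through centred openings of width $2^{-i}e^{-s_i}$, where $s_i\ge1$. By (a), the resulting domain is IU exactly when $4^{-i}s_i\to0$. Condition (1.2) already fails for $s_i=4^i/i$.

Without the area assumption, a second condition appears.

**Theorem 3.** *Let $\Phi$ be a conformal map of the unit disc onto $D\subset\mathbb C$. Then $D$ is IU if and only if*
$$\lim_{|z|\to1}(1-|z|)^2|\Phi'(z)|^2\log\frac1{1-|z|}=0\tag{1.3}$$
*and*
$$\lim_{r\to1}\ \sup_{|\zeta|=1}\int_{r<|z|<1}\frac{(1-|z|)^2}{|\zeta-z|^2}\,|\Phi'(z)|^2\,dA(z)=0.\tag{1.4}$$

The identity $T=2\Theta$ comes from a theorem valid in the setting of [ABM]. Fix a small closed ball $B_0\subset D$ centred at $o$. Let $g(x)$ be the probability that Brownian motion from $x$ hits $B_0$ before leaving $D$. Set
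$$u=-\log g,\qquad D_s=\{u>s\},\qquad L_j=\{j-1<u<j+1\}.$$
Since $g\asymp\min(1,G(\cdot,o))$, we have $\Theta(D)=\limsup_{s\to\infty}s/\lambda(D_s)$.

**Theorem 4.** *Let $M$ be a complete noncompact Riemannian manifold of dimension at least two, with Ricci curvature bounded below and $\inf_x|B(x,1)|>0$. Let $D\subset M$ be a domain with $\lambda(D)>0$. Then $T(D)\ge2\Theta(D)$. Equality holds if*
$$\sum_{j\ge1}\frac1{\lambda(L_j)}<\infty,\tag{1.5}$$
*and (1.5) holds whenever $\dim M=2$ and $|D|<\infty$.*

Condition (1.2) gives $\sum_j1/\lambda(D_j)<\infty$, which implies both (1.5) and $\Theta=0$. So Theorem 4 contains the IU criterion of [Ai] and [ABM].

Our last theorem shows that no bi-Lipschitz invariant criterion, such as that of Theorem 1, can characterize IU in higher dimensions.

**Theorem 5.** *For every $n\ge3$ and $\varepsilon>0$ there are a bounded IU domain $D\subset\mathbb R^n$ and an invertible linear map $A$ with $\|A-I\|<\varepsilon$ such that $AD$ is not IU.*

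### Sources of ideas

The decomposition into layers $L_j$ goes back to Cranston and McConnell [CM] and Chung [Ch], who used it to bound expected lifetimes. Our main step, Proposition 9, uses it to bound exponential moments all the way up to the spectral threshold.

Section 4 uses Agmon's method [Ag] and discs with negligible complement, as in Maz'ya and Shubin [MS]. It also uses a Hardy inequality of the kind recently proved in [CXYYZ]. Section 5 uses a theorem of Frazier, Nazarov and Verbitsky [FNV]. Theorems 3 and 5 were suggested by results on Markov chains: uniform mixing times are robust on trees [HP], but sensitive to bounded perturbations in general [He].

## 2. Preliminaries

In Sections 2 and 3, $M$ and $D$ are as in Theorem 4. Let $X$ be Brownian motion with generator $\Delta$, killed on leaving $D$. Write $P_t$ for its semigroup and $\tau_U$ for the exit time from $U$. The function $g$ is positive, locally Lipschitz and superharmonic. It lies in $L^2(D)$ because $\lambda(D)>0$. We set $g=0$ at the cemetery.

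Let $\sigma_s=\inf\{t\ge0:u(X_t)\le s\}$. The strong Markov property gives
$$\mathbb P_x(\sigma_s<\infty)\le e^sg(x).\tag{2.1}$$
Let $\mathbb Q_x$ denote probability and expectation conditioned on $\sigma_0<\infty$. Up to time $\sigma_0$ the conditioned process is strong Markov. For stopping times $\tau\le\sigma_0$ and $\mathcal F_\tau$-measurable $Y\ge0$,
$$\mathbb Q_x[Y]=\mathbb E_x[Y\,g(X_\tau)]/g(x).\tag{2.2}$$
Schur's test gives
$$e^{-t\lambda(U)}\le\sup_x\mathbb P_x(\tau_U>t).\tag{2.3}$$

We use Bishop–Gromov volume comparison and the Gaussian bound [SC, Chapter 5]
$$p_M(t,x,y)\le C(V_xV_y)^{-1/2}e^{-d(x,y)^2/Ct},\qquad V_x=|B(x,\sqrt t)|,\tag{2.4}$$
which holds on every bounded time interval.

**Lemma 6.** *For each $\theta\in(0,1)$ there is $A_\theta\ge1$ with the following property. If $U\subset D$ is open and $\lambda(U)\ge A_\theta$, then $\sup_x\mathbb E_xe^{\theta\lambda(U)\tau_U}\le A_\theta$. In particular, $\mathbb E_x\tau_U\le C/\lambda(U)$ when $\lambda(U)$ is large.*

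*Proof.* Write $\lambda=\lambda(U)$, and let $0<\varepsilon<1$ and $t\le1$. By the spectral theorem,
$$p_U(t,x,y)\le e^{-(1-\varepsilon)\lambda t}\sqrt{p_M(\varepsilon t,x,x)\,p_M(\varepsilon t,y,y)}\le C_\varepsilon e^{-(1-\varepsilon)\lambda t}(V_xV_y)^{-1/2}.$$
Insert this and (2.4) into $p_U\le p_U^{1-\varepsilon}p_M^\varepsilon$ and integrate in $y$. Volume comparison gives
$$\mathbb P_x(\tau_U>t)\le C_\varepsilon e^{-(1-\varepsilon)^2\lambda t}\qquad(t\le1).$$
If $\varepsilon\lambda\ge\log C_\varepsilon$, the Markov property extends this to all $t$, with $(1-\varepsilon)^2-\varepsilon$ in place of $(1-\varepsilon)^2$. Choose $\varepsilon$ so that this number exceeds $\theta$. ∎

Define
$$\mu(s)=\sup_{x\in D}\frac1{g(x)}\int_{D_s}G(x,y)g(y)\,dy.$$
The next lemma collects known facts; compare [DS, Ai, Mu].

**Lemma 7.**

*(a) If $\mathbb P_x(\tau_D>t)\le Cg(x)$ for all $x$, then $T(D)\le2t$.*

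*(b) If (1.1) holds for some $t$, then $\varphi\le Cg$.*

*(c) If $D$ is IU, then $\mu(s)\to0$ as $s\to\infty$.*

*Proof.* (a) For $\varepsilon>0$,
$$p_D(2t+\varepsilon,x,y)\le\|p_M(\varepsilon,\cdot,\cdot)\|_\infty\,\mathbb P_x(\tau_D>t)\,\mathbb P_y(\tau_D>t)\le C_\varepsilon g(x)g(y).$$
This kernel is Hilbert–Schmidt, so a ground state $\varphi$ exists. It is superharmonic and bounded below on $B_0$, so $g\le C\varphi$.

(b) The operator $P_t$ is compact, so there is a spectral gap $\gamma>0$. Since $\|p_D(t,x,\cdot)\|_2\le C\varphi(x)$, we have
$$|e^{\lambda(D)t'}p_D(t',x,y)-\varphi(x)\varphi(y)|\le Ce^{-\gamma t'}\varphi(x)\varphi(y)\qquad(t'\ge2t).$$
For large $t'$ this gives $g\ge P_{t'}g\ge c\varphi$.

(c) Split $\int_0^\infty P_t(g1_{D_s})\,dt$ at an arbitrary $t_0>0$. The first part is at most $t_0g$. The second is at most $C_{t_0}\varphi\int_{D_s}\varphi g$. By (b), $\limsup_{s\to\infty}\mu(s)\le t_0$. ∎

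## 3. The threshold time

For use in Section 6, we allow the process to be stopped on leaving an open set $Z\subset D$. For Theorem 4 one takes $Z=D$. Put
$$Z_s=Z\cap D_s,\qquad \Theta_Z=\limsup_{s\to\infty}s/\lambda(Z_s).$$

**Lemma 8.** *Let $t>t'>\Theta_Z$ and $\lambda_j=j/t'$. Suppose that*
$$\sup_x\mathbb Q_x\big[e^{\lambda_j(\sigma_{j+1}\wedge\tau_Z)}\big]\le e^{o(j)}\qquad(j\to\infty).\tag{3.1}$$
*Then $\mathbb P_x(\tau_Z>t)\le Cg(x)$ for all $x\in D$.*

*Proof.* Choose $\theta<1$ and $j_0$ such that, for $j\ge j_0$, we have $\lambda_j\le\theta\lambda(Z_j)$ and $\lambda(Z_j)\ge A_\theta$, and the supremum in (3.1) is finite.

By (2.1), the event $\sigma_{j_0}\le t$ has probability at most $e^{j_0}g(x)$. Outside it, $\sigma_{j+1}\le t<\sigma_j$ for some $j\ge j_0$. If also $\tau_Z>t$, the path stays in $Z_j$ during $[\sigma_{j+1},t]$. Lemma 6 and the strong Markov property give
$$\begin{aligned}\mathbb P_x(\sigma_{j+1}\le t<\sigma_j\wedge\tau_Z)&\le A_\theta e^{-\lambda_jt}\,\mathbb E_x[e^{\lambda_j\sigma_{j+1}};\sigma_{j+1}<\tau_Z]\\&\le A_\theta e^{-jt/t'}e^{j+1}e^{o(j)}g(x).\end{aligned}$$
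The second line uses (2.2) and $g(X_{\sigma_{j+1}})\ge e^{-j-1}$. Since $t>t'$, the sum over $j$ converges. ∎

**Proposition 9.** *For each $\theta\in(0,1)$ there is $C$ with the following property. If $s\ge1$ is an integer, $\lambda(Z_s)\ge C$ and $0<\lambda\le\theta\lambda(Z_s)$, then*
$$\sup_x\mathbb Q_x\big[e^{\lambda(\sigma_s\wedge\tau_Z)}\big]\le\exp\Big(C\lambda\sum_{j>s}\frac1{\lambda(Z\cap L_j)}\Big).$$

*Proof.* Fix $p\in(1,1/\theta)$ and let $A=A_{p\theta}$, so that $\mathbb E_xe^{p\lambda\tau_{Z_s}}\le A$ for all $x$. Fix an integer $R$ so large that
$$\alpha=Ae^{R/p}\quad\text{and}\quad\beta=Ae^{-R}\quad\text{satisfy}\quad\alpha\beta\le\tfrac18.$$
Put $a_i=s+iR$. For $i\ge1$ let
$$W_i=Z\cap\{a_{i-1}<u<a_{i+1}\},\qquad m_i=\sum_{a_{i-1}<j<a_{i+1}}\frac1{\lambda(Z\cap L_j)}.$$

*Step 1: $\mathbb E_x\tau_{W_i}\le C_Rm_i$.* Starting from $x\in W_i$, choose $j\in(a_{i-1},a_{i+1})$ with $x\in L_j$, and run the process until it leaves $Z\cap L_j$. It has then either left $W_i$ or reached an integer level $j'$. In the second case run it until it leaves $Z\cap L_{j'}$, and continue in this way.

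By Lemma 6, each step has conditional mean duration at most $Cm_i$. By (2.1), a step from an integer level ends one level lower with probability at most $e^{-1}$. Any $2R$ consecutive steps with no downward move take the process out of $W_i$. So the expected number of steps is at most $1+2R(1-e^{-1})^{-2R}$, which proves the claim.

*Step 2: one exit under $\mathbb Q_x$.* Let $a_{i-1}<u(x)\le a_i$ and $\tau=\tau_{W_i}$. The density $g(X_\tau)/g(x)$ in (2.2) is at most $e^R$. On the event $\mathcal U=\{u(X_\tau)=a_{i+1}\}$ it is at most $e^{-R}$. Therefore
$$\mathbb Q_x[e^{\lambda\tau}]\le\big(\mathbb Q_x[e^{p\lambda\tau}]\big)^{1/p}\le\alpha,\qquad\mathbb Q_x[e^{\lambda\tau};\mathcal U]\le\beta.$$
Also $e^{\lambda\tau}-1=\lambda\int_0^\tau e^{\lambda(\tau-t)}dt$. So the Markov property and Step 1 give
$$\mathbb Q_x[e^{\lambda\tau}-1]\le e^RA\lambda\,\mathbb E_x\tau\le C\lambda m_i=:\gamma_i.$$

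*Step 3: recursion.* For $N\ge0$ let
$$F_i=F_i(N)=\sup\big\{\mathbb Q_x[e^{\lambda(\sigma_{a_{i-1}}\wedge\tau_Z\wedge N)}]:a_{i-1}<u(x)\le a_i\big\}.$$
Off $\mathcal U$ we have $\sigma_{a_{i-1}}\wedge\tau_Z=\tau$, $\mathbb Q_x$-almost surely. On $\mathcal U$, split the remaining time when the process returns to level $a_i$. The strong Markov property yields
$$F_i\le\min(\alpha,1+\gamma_i)+\beta(F_iF_{i+1}-1).\tag{3.2}$$

The function $F(N)=\sup_iF_i(N)$ is continuous, because $F(N)\le F(N+h)\le e^{\lambda h}F(N)$. It starts at $F(0)=1$. By (3.2), $F\le\alpha+\beta F^2$, so $F$ never equals $2\alpha$. Hence $F<2\alpha$ for all $N$.

Put $f_i=F_i-1$. Since $F_iF_{i+1}-1=F_{i+1}f_i+f_{i+1}$, inequality (3.2) gives $f_i\le\gamma_i+\frac14f_i+\frac14f_{i+1}$. Thus
$$f_i\le\tfrac43\gamma_i+\tfrac13f_{i+1}.$$
The $f_i$ are bounded, so iteration gives $\sum f_i\le2\sum\gamma_i$. Finally, for every $x$,
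$$\mathbb Q_x[e^{\lambda(\sigma_s\wedge\tau_Z\wedge N)}]\le\prod_iF_i\le\exp\Big(2\sum_i\gamma_i\Big).$$
Each $j>s$ occurs in at most two of the sums $m_i$. Let $N\to\infty$. ∎

Tails of a convergent series tend to zero. So Proposition 9 with $s=j+1$ supplies (3.1) whenever the layer series converges, and Lemma 8 gives
$$\sum_j\frac1{\lambda(Z\cap L_j)}<\infty\ \text{ and }\ t>\Theta_Z\quad\Longrightarrow\quad\mathbb P_x(\tau_Z>t)\le C_t\,g(x).\tag{3.3}$$

*Proof of Theorem 4.* Suppose (1.1) holds at time $t$. By Lemma 7(b), $p_D(t,x,y)\le Ce^{-2s}$ on $D_s\times D_s$. Let $0<\varepsilon<1$. By (2.4) and the volume bounds, $\sup_x\int p_M(t,x,y)^\varepsilon dy<\infty$. So (2.3) gives
$$e^{-t\lambda(D_s)}\le\sup_{x\in D_s}\int_{D_s}p_D^{1-\varepsilon}p_M^{\varepsilon}\,dy\le Ce^{-2(1-\varepsilon)s}.$$
Letting $s\to\infty$ and then $\varepsilon\to0$ shows that $t\ge2\Theta$. Thus $T\ge2\Theta$.

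Under (1.5), the reverse inequality follows from (3.3) with $Z=D$ and Lemma 7(a).

If $\dim M=2$, then $p_M(t,\cdot,\cdot)\le C/t$ for $t\le1$. Taking $t=eC|U|$ in (2.3) gives $1/\lambda(U)\le eC|U|$ when $|U|$ is small. Since $\sum_j|L_j|\le2|D|$, finite area implies (1.5). ∎

## 4. The geometric meaning of $\Theta$

In this section $D\subset\mathbb R^2$ is any domain with $\lambda(D)>0$, possibly of infinite area.

**Proposition 10.** *We have $c_\eta\Gamma(D)\le\Theta(D)\le C_\eta\Gamma(D)$.*

Theorem 1 follows from this and Theorem 4.

### 4.1. Free discs

We say that a disc $B$ is *$\eta$-free for $U$* if $\operatorname{cap}(\overline B\setminus U)<\eta\,r(B)$. We use three standard facts [Ra, Chapter 5]:

- A continuum of diameter $d$ has capacity at least $d/4$.
- A compact subset of a line with length $d$ has capacity at least $d/4$.
- Capacity does not increase under 1-Lipschitz maps.

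**Lemma 11.** *Let $B=B(x,r)$, let $U\subset D$ be open, and let $\eta\le\eta_0$.*

*(a) If $x\in U$ and $B$ is not $\eta$-free for $U$, then $\mathbb P_x(\tau_U\le C_\eta r^2)\ge c_\eta$. Consequently, if $\lambda(U)<c'_\eta r^{-2}$, some disc of radius $r$ is $\eta$-free for $U$.*

*(b) If $B$ is $\eta$-free for $U$, then $\lambda(B\cap U)\le Cr^{-2}$, and $U$ contains a circle $\partial B(x,r')$ with $r/2<r'<r$.*

*(c) There is an absolute constant $K$ with the following property. Let $B$ be free, and let $E_1,E_2\subset\frac12B$ be continua of diameter at least $r/32$, with $E_1\subset D$. Then some $y\in E_2\cap D$ satisfies $u(y)\le\max_{E_1}u+K$.*

*Proof.* For compact $E\subset\overline B$, let $e_E$, $\nu_E$ and $\operatorname{Cap}E$ be its equilibrium potential, equilibrium measure and Green capacity in $2B$. On $\overline B\times\overline B$, the Green function of $2B$ equals $\frac1{2\pi}\log(r/|y-z|)+O(1)$ and is bounded below by a positive constant. Hence
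$$2\pi/\operatorname{Cap}E=\log(r/\operatorname{cap}E)+O(1),\qquad e_E\ge c\operatorname{Cap}E\ \text{ on }\overline B.\tag{4.1}$$
Take $E=\overline B\setminus U$, with $U=D$ in part (c).

(a) By (4.1), Brownian motion from $x$ hits $E$ before leaving $2B$ with probability at least $2c_\eta$. For large $C_\eta$, it stays in $2B$ longer than $C_\eta r^2$ with probability at most $c_\eta$. This proves the first statement. The second follows from (2.3).

(b) Here $\|\nabla e_E\|_2^2=\operatorname{Cap}E$ is small, and $\|e_E\|_2^2\le Cr^2\operatorname{Cap}E$. The eigenvalue bound follows from the test function $\chi(1-e_E)$, where $\chi$ is a standard cutoff for $B$. The set $\{|y-x|:y\in E\}$ has length at most $4\eta r<r/2$, which gives the circle.

(c) By (4.1) applied to $\frac12B$, unkilled Brownian motion from any point of $\frac12B$ hits $E_1$ before leaving $B$ with probability at least an absolute constant $c>0$. Moreover,
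$$\int e_E\,d\nu_{E_2}=\int e_{E_2}\,d\nu_E\le\operatorname{Cap}E,$$
while the mass of $\nu_{E_2}$ is bounded below. If $\eta_0$ is small, then $e_E\le c/2$ on a nonpolar subset of $E_2$. Since $e_E=1$ quasi-everywhere on $E$, this subset contains a point $y\in D$. From $y$, the set $E_1$ is hit before leaving $D$ with probability at least $c/2$. Hence $g(y)\ge\frac c2\min_{E_1}g$. ∎

By (b), $R_0:=\sup_D\rho$ is finite and $\operatorname{diam}D\ge R_0$. Capacity is continuous along decreasing sequences of compact sets. It follows that $B(x,\rho(x))$ is not free and that $\rho$ is lower semicontinuous. Since $\rho\ge\delta$, the function $k$ is locally Lipschitz, with $|\nabla k|\le1/\rho$ almost everywhere.

### 4.2. Proof that $\Gamma\le C_\eta\Theta$

A Hardy inequality with a capacitary distance, answering a question of Maz'ya, was proved in [CXYYZ] using killed Brownian motion. We include a short proof of the version we need.

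**Lemma 12.** *For $f\in C_c^\infty(D)$ we have $\int f^2\rho^{-2}\le C_\eta\int|\nabla f|^2$.*

*Proof.* Fix $x\in D$. By Lemma 11(a), there is $t=2^m\asymp_\eta\rho(x)^2$ with $1-P_t1(x)\ge c_\eta$. Write
$$f(x)(1-P_t1(x))=(f-P_tf)(x)+\int p_D(t,x,y)(f(y)-f(x))\,dy.$$
The mean of $|f-f(x)|$ over $B(x,R)$ is at most $CR\,\mathcal M|\nabla f|(x)$, where $\mathcal M$ is the Hardy–Littlewood maximal operator. Since $p_D\le p_{\mathbb R^2}$, the last integral is at most $C\sqrt t\,\mathcal M|\nabla f|(x)$ in absolute value. Thus
$$\frac{f^2}{\rho^2}\le C_\eta\sum_{m\in\mathbb Z}2^{-m}|f-P_{2^m}f|^2+C_\eta(\mathcal M|\nabla f|)^2.$$
Now integrate. The second term is controlled by the maximal theorem. The first is controlled by the spectral theorem, because $\sum_m2^{-m}(1-e^{-2^m\lambda})^2\le C\lambda$. ∎

Testing the superharmonicity of $g$ against $f^2/g$ gives
$$\int f^2|\nabla u|^2\le4\int|\nabla f|^2\qquad(f\in C_c^\infty(D)).\tag{4.2}$$
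Let $\chi=\min(1,(u-s)_+/2)$. Then $\chi f\in H_0^1(D_s)$, and $\|\nabla(\chi f)\|_2\le2\|\nabla f\|_2$ by (4.2). Hence
$$\int_{D_{s+2}}f^2\le\frac4{\lambda(D_s)}\int|\nabla f|^2\qquad(f\in C_c^\infty(D)).\tag{4.3}$$

**Lemma 13.** *Let $\psi\ge0$ be locally Lipschitz in $D$, and let $H>0$. Suppose that $\int f^2|\nabla\psi|^2\le H^2\int|\nabla f|^2$ for all $f\in C_c^\infty(D)$. Then*
$$\limsup_{s\to\infty}\frac{s}{\lambda(\{\psi>s\})}\le16H\,\Theta(D).$$

*Proof.* Exhaust $D$ by smooth relatively compact domains containing $B_0$. Let $g_m\uparrow g$ be the corresponding equilibrium potentials of $B_0$. With $h=e^{\psi/2H}$,
$$\|\nabla(hg_m)\|_2^2=\int g_m^2|\nabla h|^2+\int\nabla g_m\cdot\nabla(h^2g_m)\le\tfrac14\|\nabla(hg_m)\|_2^2+C.$$
Indeed, the last integral is the integral of $h^2$ against the equilibrium measure of $B_0$, whose mass decreases with $m$. Since $\lambda(D)>0$, we get $\int e^{\psi/H}g^2<\infty$. So the set $E_s=\{\psi>4Hs,\ u\le s+2\}$ has area at most $Ce^{-2s}$.

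Let $f\in C_c^\infty(\{\psi>4Hs\})$. By (4.3) and the Sobolev inequality $\|f\|_4\le C_D\|\nabla f\|_2$,
$$\int f^2\le\int_{D_{s+2}}f^2+|E_s|^{1/2}\|f\|_4^2\le\Big(\frac4{\lambda(D_s)}+Ce^{-s}\Big)\int|\nabla f|^2.$$
The lemma follows. ∎

By Lemma 12, Lemma 13 applies to $\psi=k$. If $B$ is free, then $B\cap D\subset\{k>k(B)-1\}$. Lemma 11(b) therefore gives
$$r(B)^2\le C/\lambda(\{k>k(B)-1\}).$$
Hence $\Gamma\le C_\eta\Theta$.

### 4.3. Proof that $\Theta\le C_\eta\Gamma$

Near very small holes, $u$ can be large although $k$ is not. The next lemma shows that this cannot happen along a whole circle, unless the circle is exponentially small.

**Lemma 14.** *There are absolute constants $c,C>0$ such that, for every circle $S\subset D_s$ of radius $r\le1$,*
$$\inf_Sk\ge cs-C\log(1/r)-C_D.$$

*Proof.* For $a>0$, the open set $O_a=\{u<a\}$ is connected. Indeed, by (2.2), the conditioned process from $x\in O_a$ reaches level $a$ before $B_0$ with probability at most $e^{u(x)-a}<1$. Fix $a_0$ with $\operatorname{diam}O_{a_0}\ge R_0/2$.

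For $a_0\le a\le s$, let $V_a$ be the component of $\mathbb R^2\setminus\overline{O_a}$ that contains $S$. These sets decrease as $a$ increases. We have $u\ge a$ on $V_a\cap D$ and $u=a$ on $\partial V_a\cap D$. Put $v_a=\min(R_0,\operatorname{diam}V_a)$.

Consider the values $a=a_0,a_0+K,a_0+2K,\dots$ with $a+K\le s$. Call $a$ *good* if $v_{a+K}\ge v_a/2$. Since $\min(R_0,2r)\le v_a\le R_0$, at most $\log_2(1/r)+C_D$ of these values are not good.

Let $\gamma$ be a rectifiable curve in $D$ from $o$ to $S$, and let $t_a$ be the last time at which $\gamma\notin V_a$. Then $u(\gamma(t_a))=a$, and $t_a$ increases strictly with $a$. It suffices to show that for each good $a$, the arc $J=\gamma[t_a,t_{a+K}]$ satisfies $\int_Jds/\rho\ge1/4$.

Suppose not, and let $d=\operatorname{diam}J>0$. Then $\rho(x)>4d$ for some $x\in J$. So $B(x,4d)$ is free and $d<R_0/4$. Since $J\subset\overline{V_a}$, we also have $d\le v_a\le2v_{a+K}$.

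The connected open sets $O_a$ and $V_{a+K}$ thus have diameter at least $d/2$, and their closures meet $J$. They therefore contain continua $E_1\subset O_a$ and $E_2\subset V_{a+K}$ that lie in $B(x,2d)$ and have diameter at least $d/8$. Lemma 11(c) gives a point of $V_{a+K}\cap D$ where $u<a+K$. This is a contradiction. ∎

Now let $0<b<\Theta$. There are arbitrarily large $s$ with $\lambda(D_s)<s/b$. For such $s$, Lemma 11(a) gives a disc $B$ that is $(\eta/2)$-free for $D_s$ and has $r(B)^2=c_\eta b/s$. Then $\frac12B$ is free.

By Lemma 11(b), $\frac12B$ is surrounded by a circle $S\subset D_s$ of radius less than $r(B)$. This circle misses $B_0$, so for large $s$ the point $o$ lies outside it. Lemma 14 gives
$$k(\tfrac12B)\ge\inf_Sk\ge cs-O(\log s).$$
Hence $\Gamma\ge c'_\eta b$. This completes the proofs of Proposition 10 and Theorem 1. ∎

*Proof of Corollary 2.* (a) Take $\eta\le\kappa/4$. If $B$ is free, then $\frac34B$ cannot meet $\partial D$, and so it lies in $D$. Thus $\delta\le\rho\le\frac43\delta$ and $\frac34q\le k\le q$.

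A free disc $B$ centred at $x$ has $r(B)\le\frac43\delta(x)$ and $k(B)\le q(x)$. Conversely, the disc $B=B(x,\delta(x)/2)$ is free and has $k(B)\ge\frac34q(x)-1$. Therefore
$$\Gamma(D)\asymp\limsup_{q(x)\to\infty}\delta(x)^2q(x).\tag{4.4}$$
This step does not use finite area. Now apply Theorem 1.

(b) Composition with $F$ preserves $L^2$ norms and Dirichlet integrals up to factors depending on $L$. Let $u'$ be the function $u$ of the domain $D'$. By (4.2) in $D'$, the function $\psi=u'\circ F$ satisfies the hypothesis of Lemma 13 with $H=C_L$. Hence $\Theta(D')\le C_L\Theta(D)$, and Theorem 1 applies. ∎

## 5. Simply connected domains

We use the following result [FNV, Theorem 1.1]. Let $\mathcal K$ be a symmetric kernel with values in $(0,\infty]$ on a $\sigma$-finite measure space, and suppose that $1/\mathcal K$ satisfies a quasi-triangle inequality. If the associated operator has $L^2$ norm at most $1/2$, then the iterated kernels $\mathcal K_1=\mathcal K,\mathcal K_2,\dots$ satisfy
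$$\sum_{i\ge1}\mathcal K_i\le\mathcal K\exp(C\mathcal K_2/\mathcal K).\tag{5.1}$$
Here $C$ depends only on the quasi-triangle constant, since the proof in [FNV] uses only an upper bound for the norm.

*Proof of Theorem 3.* Take $o=\Phi(0)$, so that $g(\Phi(z))\asymp1-|z|$.

*Step 1: the meaning of (1.3).* By Koebe's theorem, (1.3) says that $\delta^2q\to0$ as $q\to\infty$. It implies that the inradius is finite, so $\lambda(D)>0$ by Lemma 11(a). By Proposition 10 and (4.4), condition (1.3) holds if and only if $\lambda(D)>0$ and $\Theta(D)=0$.

*Step 2: given (1.3), condition (1.4) is equivalent to $\mu(s)\to0$.* We have
$$G(\Phi(z),\Phi(y))=\frac1{4\pi}\log\frac1{1-b},\qquad b=\frac{(1-|z|^2)(1-|y|^2)}{|1-z\bar y|^2}.$$
Change variables in the definition of $\mu$. Since $G\ge b/4\pi$, Fatou's lemma as $z\to\zeta$ shows that $\mu(s)\to0$ implies (1.4).

For the converse, write $z=|z|\zeta$. Where $b\le1/2$ we have $G\le Cb$. Since $|\zeta-y|\le2|1-z\bar y|$, this part of the integral is controlled by (1.4). The region $b>1/2$ is a hyperbolic disc of fixed radius about $z$. It contributes at most
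$$C\sup\{(1-|y|)^2|\Phi'(y)|^2:\Phi(y)\in D_s\},$$
which tends to zero by (1.3).

The necessity of (1.3) and (1.4) now follows from Theorem 4 and Lemma 7(c).

*Step 3: sufficiency.* Put $m(\Phi(z))=1-|z|^2$ and $\mathcal K(x,x')=G(x,x')/(m(x)m(x'))$. Then
$$d(z,y):=\frac1{\mathcal K(\Phi(z),\Phi(y))}=4\pi\int_0^1|z-y|^{2\vartheta}\,|1-z\bar y|^{2-2\vartheta}\,d\vartheta.$$
If $|z-v|\ge|v-y|$, then $|z-y|\le2|z-v|$ and $|1-z\bar y|\le2|1-z\bar v|$. By symmetry, $d(z,y)\le4\max(d(z,v),d(v,y))$ for all $v$.

Fix $t'>0$ and put $\lambda_j=j/t'$. Define
$$\mathcal Tf=\lambda_j\int_{D_{j+1}}G(\cdot,y)f(y)\,dy.$$
By (4.3), the norm of $\mathcal T$ on $L^2(D_{j+1})$ is at most $4\lambda_j/\lambda(D_{j-1})$. This is at most $1/2$ for large $j$, because $\Theta=0$.

Apply (5.1) with the measure $\lambda_jm^2\,1_{D_{j+1}}dx$. The corresponding operator is unitarily equivalent to $\mathcal T$. The function $h=G(\cdot,o)$ is comparable to $g$ on $D_0$, so on $D_0$ we obtain
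$$\sum_{i\ge0}\mathcal T^ih\le h\exp(C\,\mathcal Th/h)\le h\exp(C\lambda_j\mu(j+1)).$$
For $x\in D_{j+1}$, Kac's moment formula now gives
$$g(x)\,\mathbb Q_x[e^{\lambda_j\sigma_{j+1}}]=\sum_{i\ge0}(\lambda_jG_{D_{j+1}})^ig(x)\le\sum_{i\ge0}\mathcal T^ig(x)\le Cg(x)e^{o(j)}.$$
So (3.1) holds with $Z=D$ for every $t'>0$. By Lemmas 8 and 7(a), $D$ is IU. ∎

## 6. Instability in higher dimensions

It suffices to construct a bounded domain $D\subset\mathbb R^3$ and a number $a>1$ such that $D$ is not IU, while $D'=\operatorname{diag}(a,1,1)D$ is IU. Indeed, two consecutive domains in the sequence $\operatorname{diag}(a^{i/N},1,1)D$, $0\le i\le N$, then prove Theorem 5 for $n=3$ when $N$ is large. For $n>3$, take the product with a cube; the heat kernel and the ground state both factorize.

The domain offers Brownian motion a slow route and many fast routes to $B_0$. The linear map changes which route the conditioned process takes.

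### 6.1. Construction

We will choose a small $\epsilon>0$, then a large $a$, then a large integer $N_1$. The constants $c_0,c_1,C_0,C_2$ below are absolute. Other constants may depend on $\epsilon$, $a$ and $N_1$. Put
$$w_m=\frac1{m\log m},\qquad\ell_m=m^2\log m,\qquad\omega_m=\frac1{\epsilon\ell_m},\qquad N_{i+1}=N_i^3.$$
Then
$$\sum_{m/2<l<m}w_l^{-1}\asymp\sum_{2\le l\le m}w_l^{-1}\asymp\ell_m,\qquad w_m^{-2}=\ell_m\log m.\tag{6.1}$$

*Row $i$* consists of the indices $N_i\le m<N_{i+1}$. For these indices let
$$S_m=(\xi_m,\xi_m+w_m)\times(2^{-i},2^{-i}+w_m),\qquad\xi_m=\sum_{N_i\le l<m}w_l.$$
For large $N_1$, these squares are disjoint, they lie in $(0,2)^2$, and $\omega_m<w_m/2$. Let $D$ be the union of the following sets.

- The *base* $(-3,3)^2\times(-1,0)$, in which we place $B_0$.
- The *columns* $R_m=S_m\times(1,2)$.
- A *window* in the common wall of each two consecutive columns $R_m,R_{m+1}$ of a row. It is an open square of side $w_m/2$, centred at $x_2=2^{-i}+w_m/2$. Its centre has height $1+w_m$ for odd $m$ and $2-w_m$ for even $m$.
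- The *tubes* $F_m=S'_m\times[0,1]$. Here $S_m'$ is the open rectangle concentric with $S_m$, with side $\omega_m/a$ in direction $x_1$ and side $\omega_m$ in direction $x_2$.

We use three standard estimates.

**(H)** Harnack's inequality in the form $|\nabla u|\le3/\operatorname{dist}(\cdot,\partial D\cup B_0)$, and likewise in $D'$.

**(S)** Before leaving a vertical slab of small width $w$, Brownian motion moves vertically by $1/4$ with probability at most $e^{-c_0/w}$. It stays in the slab for time $t$ with probability at most $2e^{-t/w^2}$.

**(B)** The scale-invariant boundary Harnack principle along the walls of a rectangular tube. In particular, suppose two positive harmonic functions vanish on the lateral walls of a piece of tube whose length is comparable to its width. Then, on the middle cross-section, their ratio is comparable to its value at the centre.

In either domain, $\Omega$ denotes the part where $x_3>0$.

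### 6.2. The domain $D'$ is IU

Here $g$, $u$, $\delta$, columns and tubes all refer to $D'$. The tubes now have square cross-section of side $\omega_m$. Integrating (H) along their axes gives $u\le C\log(2/\delta)$ in the base, and
$$u\le C_0\epsilon\ell_m+C/w_m+C\log(2/\delta)\qquad\text{on }(F_m\cup\overline{R_m})\cap D'.\tag{6.2}$$
Since $\delta\le\omega_m$ in $F_m$, there is a constant $C_*$ such that the open set $Z=\{u\delta<C_*\}$ contains $D'\cap\{x_3\le1\}$.

*Step 1: survival in $Z$.* For each $x\in D'$, the ball $B(x,2\delta(x))$ contains a planar piece of $\partial D'$ of area at least $c\delta(x)^2$. Hence $\mathbb P_x(\tau_{D'}\le\delta(x)^2)\ge c$. On $Z_s$ we have $\delta<C_*/s$, so (2.3) gives $\lambda(Z_s)\ge cs^2$. By (3.3), for every $t>0$,
$$\mathbb P_x(\tau_Z>t)\le C_tg(x).\tag{6.3}$$

*Step 2: starting in the base.* For $y_3<1$, let $H_m(y)$ be the probability that the process reaches height $1$ and first does so in $F_m$. Let $z$ be the centre of the cross-section $F_m\cap\{x_3=\omega_m\}$. By (S) and (H), $H_m(z)\le e^{-c_0/\omega_m}$ and $g(z)\ge c\,\omega_m^C$. By (B),
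$$H_m\le C\omega_m^{-C}e^{-c_0/\omega_m}\,g$$
on this cross-section. The strong Markov property extends the inequality to all $y$ with $y_3\le0$. The coefficients are summable in $m$. Together with (6.3), this gives
$$\mathbb P_y(\tau_{D'}>t)\le C_tg(y)\qquad(y\in D',\ y_3\le0).\tag{6.4}$$

*Step 3: starting outside $Z$.* Let $x\in D'\setminus Z$, so that $x\in\overline{R_m}$ for some $m$. Since $1/\delta(x)\le u(x)/C_*$, estimate (6.2) gives $u(x)\le2C_0\epsilon\ell_m+C$.

A path from $x$ that stays in $\Omega$ until time $t$ does one of two things. It may remain among the columns and tubes of its row with index greater than $m/2$; these lie in a slab of width $3w_m$ in direction $x_2$. Otherwise, it crosses successively, from window to window, all the columns with $m/2<l<m$. Apply (S) at the first visits to the middle cross-sections of these columns. By (6.1),
$$\mathbb P_x(\tau_\Omega>t)\le2e^{-t/(9w_m^2)}+\exp\Big(-c_0\sum_{m/2<l<m}w_l^{-1}\Big)\le C_te^{-c_1\ell_m}.$$

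Fix $\epsilon=c_1/(2C_0)$, which does not depend on $a$. Then $\mathbb P_x(\tau_\Omega>t)\le C_tg(x)$. Applying (6.4) at time $\tau_\Omega$ and using superharmonicity of $g$, we obtain
$$\mathbb P_x(\tau_{D'}>2t)\le C_tg(x)\qquad(x\in D'\setminus Z).$$

Finally, apply this last bound at time $\tau_Z$ and use (6.3). We get $\mathbb P_x(\tau_{D'}>3t)\le C_tg(x)$ for all $x\in D'$ and $t>0$. By Lemma 7(a), $D'$ is IU.

### 6.3. The domain $D$ is not IU

Now all notation refers to $D$. Let $\Pi_l=F_l\cap\{x_3=1/2\}$. The tube $F_l$ lies in a slab of width $\omega_l/a$, so (S) gives
$$g\le e^{-c_0a\epsilon\ell_l}\quad\text{on }\Pi_l.\tag{6.5}$$
In particular, for each fixed $s$, the columns of row $i$ lie in $D_s$ when $i$ is large.

Let $i$ be large, and let $x$ be the centre of the last column of row $i$. For $N_i^2\le l<N_i^3$, let $z_l$ be the centre of $F_l\cap\{x_3=1-\omega_l\}$. Join $z_l$ to $B_0$ through the columns $R_l,\dots,R_{N_i}$ and the tube $F_{N_i}$. By (H) and (6.1),
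$$u(z_l)\le C_2\ell_l+C\ell_{N_i}+C\log l\le2C_2\ell_l.$$

By (B), the probability of hitting $\Pi_l$ before leaving $\Omega$ is at most $Cg/g(z_l)$ on the cross-section through $z_l$. The strong Markov property gives the same bound at $x$. By (2.2) and (6.5),
$$\mathbb Q_x(\text{hit }\Pi_l\text{ before leaving }\Omega)\le C\exp\big((2C_2-c_0a\epsilon)\ell_l\big).$$
Fix $a>1$ with $c_0a\epsilon\ge3C_2$. For large $i$, the sum of these probabilities over $l\ge N_i^2$ is at most $1/2$.

Thus, with $\mathbb Q_x$-probability at least $1/2$, the process first reaches the base through a tube of index less than $N_i^2$. It then meets every horizontal cross-section $\Sigma$ at a height in $[4/3,5/3]$ of every column $R_m$ with $N_i^2\le m\le N_i^3-2$.

Let $z$ be the centre of such a cross-section. We have
$$g\le Cw_m\,g(z)\,G(\cdot,z)\quad\text{on }\Sigma.$$
Away from the walls this follows from Harnack's inequality and $G(\cdot,z)\ge c/w_m$. Near the walls it follows from (B). By (2.2) and superharmonicity of $G(\cdot,z)$,
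$$\tfrac12g(x)\le Cw_m\,g(z)\,G(x,z).$$
By Harnack's inequality, $z$ may be replaced by any point within distance $w_m/4$. Integrating over these points gives $\int_{R_m}G(x,y)g(y)\,dy\ge c\,w_m\,g(x)$. Therefore, for every $s$,
$$\mu(s)\ge c\lim_{i\to\infty}\sum_{m=N_i^2}^{N_i^3-2}w_m=c\log\tfrac32.$$
By Lemma 7(c), $D$ is not IU. This proves Theorem 5. ∎
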